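\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hh}{{\mathbb H}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\tef}{transcendental entire function}
\renewcommand{\phi}{\varphi}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Jac}{Jac}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A straightening theorem for invariant continua]{A straightening theorem for invariant continua of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
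We show that if a non-constant holomorphic function $f$ maps a non-separating continuum $K$ into itself and has a critical point in $K$, then $f$ is quasiconformally conjugate near $K$ to a polynomial. This extends the straightening theorem of Douady and Hubbard to maps that are not polynomial-like. It applies to every transcendental entire function, whatever its growth and singular values, and whether or not its fast escaping set is a spider's web. In particular, every bounded immediate attracting or parabolic basin of an entire function is a quasiconformal copy of a basin of a polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a {\tef}, with iterates $f^n$, $n\geq 0$. The {\it Fatou set} $F(f)$ is the largest open set on which these iterates form a normal family, and the {\it Julia set} is $J(f)=\C\setminus F(f)$. We refer to~\cite{wB93} and~\cite{Mi} for the basic theory.

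On a bounded set, $f$ can be approximated as closely as we wish by polynomials. But small perturbations usually change the dynamics, so it is far from clear whether the bounded orbits of $f$ can behave in ways that are impossible for polynomials. This question is raised explicitly by Prochorov, Rempe and Waterman in~\cite{PRW}. They, and independently Drach, Pardo-Sim\'on and U\v{c}akar~\cite{DPU}, have recently settled its best known instance, by showing that there are no wandering domains with bounded orbits.

The question is well understood for one large class of functions. Let $M(r)=\max_{|z|=r}|f(z)|$, take $R>0$ such that $M(r)>r$ for $r\geq R$, put $R_n=M^n(R)$ and consider the subset
\[
A_R(f)=\{z:|f^n(z)|\geq R_n, \text{ for } n\in\N\}
\]
of the fast escaping set. This set is a {\it spider's web} if it is connected and contains the boundaries of an increasing sequence of bounded simply connected domains that exhaust the plane~\cite{RS12}. In that case an iterate of $f$ has restrictions to arbitrarily large domains that are {\it polynomial-like}: they are proper maps $U'\to U$ between simply connected domains with $U'\Subset U$. By the straightening theorem of Douady and Hubbard~\cite{DH}, such restrictions are quasiconformally conjugate to polynomials. Osborne~\cite{O12,O13}, extending work of Kisaka, used this to obtain polynomial models for the bounded dynamics of $f$.

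This approach has definite limits. Rippon and Stallard~\cite{RS13} proved that $A_R(f)$ is a spider's web whenever
\begin{equation}\label{RS}
\sum_{n\in\N}\eps_n<\infty,\quad\text{where } \eps_n=\max_{R_n\leq r\leq R_{n+1}}\frac{\log\log M(r)}{\log r},
\end{equation}
and that this condition is sharp, so the spider's web can be absent even for functions of order zero. It is always absent if $f$ is bounded on a path to infinity~\cite{RS12}.

Here we show that polynomial models for invariant continua exist without any polynomial-like restriction. A continuum $K\subset\C$ is {\it full} if $\C\setminus K$ is connected. The union of a continuum with its bounded complementary components is a full continuum, which we call its {\it filling}. If an entire function maps a continuum into itself, then it also maps the filling into itself, by the maximum principle. We write $\mu_\phi=\bar\partial\phi/\partial\phi$ for the complex dilatation of a quasiconformal map $\phi$.

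\begin{theorem}\label{main}
Let $K$ be a full continuum and let $f$ be holomorphic and non-constant in a domain containing $K$. Suppose that $f(K)\subset K$ and that $K$ contains a critical point of $f$. Then there exist a polynomial $P$ and a quasiconformal map $\phi:\C\to\C$, with $\mu_\phi=0$ almost everywhere on $K$, such that
\[
\phi\circ f=P\circ\phi\quad\text{in a neighbourhood of } K.
\]

Moreover, there exist a neighbourhood $W$ of $K$ and $\theta\in(0,1)$ with the following property. For every entire function $h$ and all sufficiently large $m$, there exist a polynomial $P_m$ of degree at most $m$ and a quasiconformal map $\phi_m:\C\to\C$, with $\mu_{\phi_m}=0$ almost everywhere on $K$, such that
\[
\phi_m\circ f=(P_m+h)\circ\phi_m\quad\text{in } W.
\]
As $m\to\infty$, we have $\|\mu_{\phi_m}\|_\infty=O(\theta^m)$ and $\phi_m(z)\to z$ uniformly.
\end{theorem}

Nothing is assumed about the topology of $K$, the recurrence of the critical points, or the multipliers of the cycles in $K$. The set $f^{-1}(K)\setminus K$ may accumulate on $K$ and run out of the domain of $f$. Correspondingly, $\phi(K)$ is in general only a part of the filled Julia set of $P$. With $h=0$, the second statement is a form of Runge's theorem in which the approximating polynomials have the same dynamics near $K$ as the function being approximated.

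Theorem~\ref{main} has the following consequence for Fatou components.

\begin{corollary}\label{fatou}
Let $f$ be a {\tef} and let $U$ be a bounded Fatou component of period $p$. If $U$ is a Siegel disc, suppose that $\partial U$ contains a critical point of $f^p$. Then there is a quasiconformal map $\phi:\C\to\C$, conformal in $U$, which conjugates $f^p$ near $\overline U$ to a polynomial that has $\phi(U)$ as a Fatou component.

The same holds with the polynomial replaced by a {\tef} $\tilde f$ for which $A_R(\tilde f)$ is a spider's web.
\end{corollary}

Thus the growth condition~\eqref{RS}, which has strong consequences for the escaping set, places no restriction on the quasiconformal types of these components. Also, theorems about polynomials can now be transferred directly. We give some examples.

\begin{corollary}\label{jordan}
Let $f$ be a {\tef}. Then every bounded component of an immediate attracting or parabolic basin of $f$ is a Jordan domain, and every bounded Siegel disc of $f$ with rotation number of bounded type is a quasidisc.
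\end{corollary}

\begin{corollary}\label{local}
(a) If $f$ and $K$ are as in Theorem~\ref{main}, then some neighbourhood of $K$ contains only finitely many non-repelling cycles of $f$.

(b) Every non-constant real analytic self-map of a compact interval that has a critical point is quasisymmetrically conjugate to the restriction of a real polynomial to an invariant interval.
\end{corollary}

{\it Remark.} We make no claim about disconnected invariant sets, or about continua without critical points. The latter include the closures of Ch\'eritat's Siegel discs bounded by pseudo-circles~\cite{Ch}. A polynomial model for one of these would contradict the conjecture of Douady and Sullivan that Siegel discs of rational maps are Jordan domains.

In the proof of the classical straightening theorem, the map is modified in an annulus which each orbit visits at most once. In the present setting an orbit may return to an annulus around $K$ infinitely often. The next result, which is the dynamical core of the paper, shows that for a suitable annulus the number of visits is nevertheless integrable.

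\begin{theorem}\label{visits}
Let $f$ and $K$ be as in Theorem~\ref{main}. Then there exist a full continuum $L\supset K$ with $f(L)\subset L$, and a Jordan domain $D\supset L$ whose closure lies in the domain of $f$, such that
\[
\sum_{n=0}^\infty\area\{z: z,f(z),\ldots,f^n(z)\in D \text{ and } f^n(z)\in Z\}<\infty,
\]
for every compact set $Z\subset D\setminus L$.
\end{theorem}

The closest earlier work, apart from~\cite{DH} and~\cite{O12,O13}, concerns the case where $K$ is a real interval. Conjugacy classes of real analytic interval maps were studied by Avila, Lyubich and de Melo~\cite{ALM}, and by Clark and van Strien~\cite{CvS}. In~\cite{CvS} the interval is enlarged to a `pruned Julia set', whose complement is uniformised to give a circle map with discontinuities. Our continuum $L$ plays a similar role. The passage to a circle map goes back to~\cite{DH} and, for univalent maps, to P\'erez-Marco~\cite{PM}. For a general continuum, however, there is no piecewise smooth circle map to which real one-dimensional theory could be applied. Lemma~\ref{expand} below is a substitute for the theorems of Ma\~n\'e~\cite{Ma}, Martens, de Melo and van Strien~\cite{MMS} and Kozlovski~\cite{Ko}, and borrows from them the principle that disjointness controls distortion. The use of area to bound a loss of hyperbolic expansion is also central to~\cite{DPU,PRW}, which build on an argument of Ye, and the main theorem of~\cite{PRW} is an ingredient of our proof. Pulling back a conformal structure only until an orbit leaves a given domain is a device also used in~\cite{Rot}, in a situation where the number of visits is bounded.

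In Section~2 we deduce Theorem~\ref{main} from Theorem~\ref{visits}. Section~3, which is independent of Section~2, contains the proof of Theorem~\ref{visits}, and the corollaries are proved in Section~4.

\section{Proof of Theorem~\ref{main}}

Let $L$ and $D$ be given by Theorem~\ref{visits}. Choose a closed annulus $Z\subset D\setminus L$ which is bounded by two analytic Jordan curves surrounding $L$ and contains no critical point of $f$. Let $W$ be the bounded component of $\C\setminus Z$, and let $Z'\subset D$ be a compact neighbourhood of $Z$ containing no critical point. For $z\in Z$, put
\[
N(z)=\#\{n\geq 0: z,f(z),\ldots,f^n(z)\in D \text{ and } f^n(z)\in Z\}.
\]
Then $N\geq1$ and, by Theorem~\ref{visits},
\begin{equation}\label{NL1}
\int_Z N\,dA<\infty,
\end{equation}
where $dA$ denotes area. Put $w=1/N^2$ on $Z$, with $1/\infty=0$, and $w=0$ off $Z$.

The idea is to deform $f$ by a dilatation in $Z$ that is bounded by a small multiple of $w$. Such a dilatation has bounded sums along orbits. On the other hand,~\eqref{NL1} will show that there are enough of these deformations to prescribe all but finitely many Taylor coefficients of the deformed map.

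Fix $z_0\in K$ and three positively oriented smooth Jordan curves: a circle $\Gamma_0$ with centre $z_0$ which bounds a closed disc in $W$, a curve $\Gamma_1$ in the interior of $Z$ surrounding $W$, and a curve $\Gamma_2\subset D\setminus Z$ surrounding $Z$.

We call a quasiconformal map $\phi:\C\to\C$ {\it admissible} if $\mu_\phi=0$ off $D$, $\|\mu_\phi\|_\infty\leq k_0$ and $\phi(z)=z+O(1/z)$ at infinity. Here $k_0>0$ is a small constant. We use the following standard facts; see~\cite[Chapter~V]{Ah}. The admissible maps form an equicontinuous family, and tend uniformly to the identity as $\|\mu_\phi\|_\infty\to0$. If $k_0$ is small, then $\partial\phi-1$ and $\partial(\phi^{-1})-1$ are bounded in $L^4(\C)$. Also, $\phi$ (in the uniform norm) and $\partial\phi-1$ (in $L^4$) depend continuously on $\mu_\phi\in L^\infty$.

We take $k_0$ so small that, for all admissible $\phi$, we have $\Gamma_0\subset\phi(W)$ and $\Gamma_2\subset\phi(D)$, while $\phi(Z)$ lies between $\Gamma_0$ and $\Gamma_2$ and contains a fixed neighbourhood of $\Gamma_1$. We put
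\[
J_\phi=\partial\phi\cdot\partial(\phi\circ f)=\partial\phi\cdot((\partial\phi)\circ f)\,f'.
\]

\begin{lemma}\label{J}
If $k_0$ is sufficiently small, then $\int_{Z'}|J_\phi|^2\,dA$ and $\int_{Z'}|J_\phi|^{-1}\,dA$ are bounded over all admissible $\phi$. Moreover,
\begin{equation}\label{square}
\left|\int_S J_\phi\,dA\right|\geq\frac12\int_S|J_\phi|\,dA,
\end{equation}
for all admissible $\phi$ and all squares $S$ that meet $Z$ and have side length less than a fixed positive constant.
\end{lemma}

\begin{proof}
On $Z'$ the map $f$ has bounded multiplicity and $|f'|$ is bounded above and below. So, by the Cauchy--Schwarz inequality, for the first statement it is enough to bound the integrals of $|\partial\phi|^4$ and $|\partial\phi|^{-2}$ over a fixed bounded set $E$. The first of these is bounded, as noted above, and so is the second, because
\[
\int_E|\partial\phi|^{-2}\,dA\leq\int_E(\Jac\phi)^{-1}\,dA=\int_{\phi(E)}(\Jac(\phi^{-1}))^2\,dA\leq\int_{\phi(E)}|\partial(\phi^{-1})|^4\,dA.
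\]

For quasiconformal maps $\psi$ of $\C$ fixing $0$ and $1$, we have $\partial\psi\to1$ in $L^2$ of the unit disc as $\|\mu_\psi\|_\infty\to0$; see~\cite[Chapter~V]{Ah}. By rescaling, on any disc we can write $\partial\phi=a_1(1+e_1)$, where $a_1\neq0$ is constant and the mean of $|e_1|^2$ over the disc tends to $0$ with $k_0$, uniformly in the disc and in $\phi$. If $S$ is small, then $f$ is univalent on $S$ with nearly constant derivative, and each of $S$ and $f(S)$ occupies a definite proportion of some disc. Hence both factors of $J_\phi$ have a representation of this type on $S$. So, if $k_0$ and $S$ are small enough, then $J_\phi=a(1+e)$ on $S$, where $a$ is constant and the mean of $|e|$ over $S$ is at most $1/3$. This gives~\eqref{square}.
\end{proof}

We now fix $k_0$. For $m'>m\geq1$, let $\T_{m,m'}$ be the complex linear span of the functions
\[
(\zeta-z_0)^{-j-1},\quad m<j\leq m',
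\]
with the norm $\|\chi\|=\max_{\Gamma_1}|\chi|$. By Schwarz's lemma in the exterior of $\Gamma_1$, there exists $\theta\in(0,1)$, depending only on the curves, such that
\begin{equation}\label{decay}
\max_{\Gamma_2}|\chi|\leq\theta^m\|\chi\|,\quad\text{for }\chi\in\T_{m,m'}.
\end{equation}

\begin{lemma}\label{dom}
There exists $c>0$ with the following property. For all $m'>m\geq1$, there is a square grid such that
\[
\sum_S\left|\int_S wJ_\phi\,(\chi\circ\phi)\,dA\right|\geq c\|\chi\|,
\]
for all admissible $\phi$ and all $\chi\in\T_{m,m'}$. The sum is over the squares $S$ of the grid that meet $Z$.
\end{lemma}

\begin{proof}
Assume that $\|\chi\|=1$ and put $F=w\,(\chi\circ\phi)$. Since $|\chi|^{1/8}$ is subharmonic away from $z_0$ and $\phi(Z)$ contains a fixed neighbourhood of $\Gamma_1$, we have
\[
1\leq C\int_{\phi(Z)}|\chi|^{1/8}\,dA\leq C\int_Z|FJ_\phi|^{1/8}N^{1/4}|J_\phi|^{-1/8}|\partial\phi|^2\,dA.
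\]
By H\"older's inequality, the last integral is at most
\[
\Big(\int_Z|FJ_\phi|\,dA\Big)^{1/8}\Big(\int_ZN\,dA\Big)^{1/4}\Big(\int_Z|J_\phi|^{-1}dA\Big)^{1/8}\Big(\int_Z|\partial\phi|^4dA\Big)^{1/2}.
\]
So, by~\eqref{NL1} and Lemma~\ref{J}, $\int_Z|FJ_\phi|\,dA\geq4c$, where $c>0$ is independent of $m,m',\chi$ and $\phi$.

Now fix $m$ and $m'$. The functions $\chi\circ\phi$ are uniformly bounded and equicontinuous on $Z$, so the functions $F$ form a relatively compact subset of $L^2(\C)$. Let $\tilde F$ be obtained by averaging $F$ over each square of the grid. As the mesh tends to $0$, we have $\|\tilde F-F\|_2\to0$, uniformly in $\chi$ and $\phi$. Hence, by Lemma~\ref{J},
\begin{align*}
\sum_S\left|\int_SFJ_\phi\,dA\right|&\geq\sum_S\left|\int_S\tilde FJ_\phi\,dA\right|-o(1)\\
&\geq\frac12\int_{Z'}|\tilde FJ_\phi|\,dA-o(1)\geq2c-o(1),
\end{align*}
uniformly in $\chi$ and $\phi$. So any sufficiently fine grid has the required property.
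\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first statement is a special case of the second, so let $h$ be entire. For admissible $\phi$, put $G_\phi=\phi\circ f\circ\phi^{-1}$ in $\phi(D)$. These maps are uniformly bounded so, by~\eqref{decay}, there exists $C_h>0$, independent of $\phi$, $m$ and $m'$, such that
\begin{equation}\label{outer}
\left|\int_{\Gamma_2}(G_\phi-h)\chi\,d\zeta\right|\leq C_h\theta^m\|\chi\|,\quad\text{for }\chi\in\T_{m,m'}.
\end{equation}
Put $\tau=C_h\theta^m/c$, and suppose that $m$ is so large that $2\tau\leq k_0$. For the moment we also fix $m'>m$, and the grid given by Lemma~\ref{dom}.

Let $\mathcal V$ be the set of functions $\nu=\tau ws$, where $s$ is constant on each square of the grid and $|s|\leq1$. This is a compact convex subset of a finite-dimensional space. For $\nu\in\mathcal V$, define $\mu=0$ off $D$ and, for almost every $z\in D$,
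\[
\mu(z)=\sum_n\nu(f^n(z))\,\frac{\overline{(f^n)'(z)}}{(f^n)'(z)},
\]
where the sum is over those $n\geq0$ for which $z,\ldots,f^n(z)\in D$. If the orbit of $z$ visits $Z$ exactly $l<\infty$ times while it remains in $D$, then the values of $N$ at these visits are $l,l-1,\ldots,1$. If it does so infinitely often, then $w=0$ at every visit. Hence
\[
\|\mu\|_\infty\leq\tau\sum_{l\geq1}l^{-2}<2\tau.
\]
Also, $\mu$ depends linearly on $\nu$, vanishes on $L$, and satisfies
\begin{equation}\label{cohom}
\mu-(\mu\circ f)\,\overline{f'}/f'=\nu\quad\text{almost everywhere in } D.
\end{equation}

Let $\phi=\phi_\nu$ be the admissible map with $\mu_\phi=\mu$. By~\eqref{cohom}, the quasiregular map $G_\phi$ is holomorphic in $\phi(D\setminus Z)$, and
\[
d(\phi\circ f)\wedge d\phi=\nu J_\phi\,dz\wedge d\bar z=-2i\,\nu J_\phi\,dA.
\]
We apply Stokes' theorem to $(G_\phi-h)\chi\,d\zeta$ between $\Gamma_0$ and $\Gamma_2$, and substitute $\zeta=\phi(z)$. This gives, for $\chi\in\T_{m,m'}$,
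\begin{equation}\label{stokes}
\int_{\Gamma_0}(G_\phi-h)\chi\,d\zeta=\int_{\Gamma_2}(G_\phi-h)\chi\,d\zeta+2i\int_Z\nu J_\phi\,(\chi\circ\phi)\,dA.
\end{equation}

Still with $\phi=\phi_\nu$, let $\mathcal E(\nu)$ be the set of $\nu'\in\mathcal V$ such that
\begin{equation}\label{linear}
\int_{\Gamma_2}(G_\phi-h)\chi\,d\zeta+2i\int_Z\nu'J_\phi\,(\chi\circ\phi)\,dA=0,\quad\text{for all }\chi\in\T_{m,m'}.
\end{equation}
This set is convex, and we claim that it is not empty. Consider the linear map
\[
\chi\mapsto\Big(2i\tau\int_SwJ_\phi\,(\chi\circ\phi)\,dA\Big)_S .
\]
By Lemma~\ref{dom},~\eqref{outer} and the choice of $\tau$, the $\ell^1$ norm of this vector is at least the modulus of the first term of~\eqref{linear}. So, by the Hahn--Banach theorem, the negative of that term is obtained by pairing the vector with a fixed vector $(s_S)$ such that $\max|s_S|\leq1$. The corresponding function $\nu'=\tau ws$ lies in $\mathcal E(\nu)$.

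The coefficients of the linear equations~\eqref{linear} depend continuously on $\nu$, so $\mathcal E$ has closed graph. By Kakutani's fixed point theorem, there exists $\nu\in\mathcal V$ with $\nu\in\mathcal E(\nu)$. For this $\nu$ the left-hand side of~\eqref{stokes} vanishes for all $\chi\in\T_{m,m'}$. In other words, the Taylor coefficients of $G_\phi-h$ at $z_0$ of orders $m+1,\ldots,m'$ are all zero.

Finally, let $m'\to\infty$, keeping $m$ and $\tau$ fixed. A subsequence of the maps just constructed converges uniformly to a quasiconformal map $\phi_m$ with $\|\mu_{\phi_m}\|_\infty\leq2\tau$. Their $\bar\partial$-derivatives converge weakly in $L^2$, so $\phi_m$ is admissible and $\mu_{\phi_m}=0$ almost everywhere on $L$. The function $G_{\phi_m}-h$ is holomorphic in the domain $\phi_m(W)$, and all its Taylor coefficients at $z_0$ of order greater than $m$ vanish. So it agrees in $\phi_m(W)$ with a polynomial $P_m$ of degree at most $m$. Since $\tau=O(\theta^m)$, this completes the proof.
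\end{proof}

\section{Proof of Theorem~\ref{visits}}

We begin by defining $L$. Let $V\supset K$ be a Jordan domain whose closure lies in the domain of $f$. For $q\in\N$, let $V_q$ be the component containing $K$ of the set $\{z:z,\ldots,f^{q-1}(z)\in V\}$. Since $f^q$ has a critical point in $K$, it is not the identity on $V_q$, so its fixed points there are isolated. We can therefore choose a Jordan domain $U$, with $K\subset U\Subset V$, whose boundary contains none of these fixed points, for any $q$. Let $L$ be the component containing $K$ of the compact set
\[
\{z:f^n(z)\in\overline U,\text{ for } n\geq0\}.
\]
Then $f(L)\subset L$. By the maximum principle, the filling of $L$ is also mapped into itself, so $L$ is full. Since $L\subset V_q$ for all $q$, every cycle in $L$ lies in $U$. Finally, $L$ is not a single point, since such a point would be a superattracting fixed point and $L$ would then contain a disc.

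We need the following result of Prochorov, Rempe and Waterman. Their hypothesis that the components concerned are simply connected holds here by the maximum principle, because $V$ is a Jordan domain.

\begin{lemma}\label{PRW}~\cite[Theorem~1.3(1)]{PRW}
Let $O$ be the interior of the set $\{z:f^n(z)\in V,\text{ for } n\geq0\}$. If $z\in O$ and the orbit of $z$ stays in a compact subset of $V$, then the component of $O$ containing $z$ is eventually periodic.
\end{lemma}

The purpose of enlarging $K$ to $L$ is to obtain the following two properties.

\begin{lemma}\label{L}
(a) Suppose that all the forward images of a non-empty open set $\Delta$ lie in one compact subset of $V$. If $z\in\Delta$ and $\dist(f^n(z),L)\to0$, then $f^n(z)\in L$ for some $n$.

(b) For each $q\in\N$ there exists $c_q>0$ such that
\[
|f^q(z)-z|\geq c_q\dist(z,L),\quad\text{for all $z$ sufficiently close to $L$}.
\]
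\end{lemma}

\begin{proof}
(a) By Lemma~\ref{PRW}, we can assume that $z$ lies in a periodic component of $O$. This component is simply connected and its return map is holomorphic near its closure. So the classification of periodic components applies; see~\cite[Theorem~5.2, Lemmas~5.5 and~16.2]{Mi}. Either the return map is conjugate to a rotation, or the orbit of $z$ converges to an attracting or parabolic cycle. In the first case $z$ is a limit point of its own orbit, so $z\in L$. In the second case the cycle lies in $L$, and hence in $U$. By the definition of $L$, sufficiently small attracting discs or attracting petals at the cycle are contained in $L$, and the orbit of $z$ eventually enters them or lands on the cycle.

(b) It is enough to prove the estimate near each of the finitely many fixed points $p$ of $f^q$ in $L$. If $(f^q)'(p)\neq1$, then it follows from $\dist(z,L)\leq|z-p|$. Otherwise,
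\[
f^q(z)=z+a(z-p)^{k+1}+\cdots,\quad\text{where } a\neq0,\ k\geq1,
\]
and we must show that $\dist(z,L)=O(|z-p|^{k+1})$. We use the local theory of parabolic points~\cite[Section~10]{Mi}. Since the cycle of $p$ lies in $U$, the set $L$ contains every curve ending at $p$ whose forward images under $f^q$ stay sufficiently close to $p$.

On each sheet of the coordinate $\zeta=-1/(ka(z-p)^k)$, the map $f^q$ takes the form $\zeta\mapsto\zeta+1+o(1)$. For large $Y$, the region $\{\Re\zeta+|\Im\zeta|>Y\}$ is forward invariant, and so corresponds to points of $L$. For large $\zeta$ with $|\arg(-\zeta)|<3\pi/4$, there is a repelling Fatou coordinate $A$, which conjugates the map to translation by $1$ and satisfies $A'(\zeta)\to1$ as $\zeta\to\infty$. For all large $|v|$, the curve $\Im A=v$ stays far from the origin, is moved along itself by the map, and runs into the above region. So these curves also correspond to points of $L$. Hence every large $\zeta$ lies within a bounded distance of a point corresponding to $L$. Since $|dz/d\zeta|=|a||z-p|^{k+1}$, the estimate follows.
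\end{proof}

Next we transfer the dynamics outside $L$ to the upper half-plane $\Hh$. We write $\Hh_\eps=\{z:0<\Im z<\eps\}$. We let $\rho$ denote distance in the hyperbolic metric $|dz|/\Im z$, and $B(z,R)$ the open hyperbolic disc with centre $z$ and radius $R$. Note that $B(z,R)$ is the Euclidean disc whose vertical diameter passes through $z$ and runs from height $e^{-R}\Im z$ to height $e^R\Im z$. For a holomorphic map $F$ between subsets of $\Hh$, we put
\[
\|DF(z)\|=|F'(z)|\,\frac{\Im z}{\Im F(z)}.
\]
The critical point is used in the next lemma to ensure that $d\geq2$.

\begin{lemma}\label{external}
There exist an integer $d\geq2$, constants $0<\eta<\eta'$ and $C_0>0$, and holomorphic maps $X$, $\Psi$ and $\Phi$ with the following properties.

(a) $X:\Hh_{\eta'}\to V\setminus L$, and $X(z)=X(z')$ if and only if $z-z'\in\Z$. The sets $D_\eps=L\cup X(\Hh_\eps)$, $0<\eps<\eta'$, are Jordan domains, compactly contained in $V$, and form a base of neighbourhoods of $L$.

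(b) $\Psi:\Hh\to\Hh$ is univalent, $\Psi(z+1)=\Psi(z)+1$, $\Im\Psi(z)\geq\Im z$, and $\Psi(z)-z$ has a finite limit as $\Im z\to\infty$.

(c) $\Phi$ is univalent in $\{|\Im z|<\eta\}$, real on $\R$, and $\Phi(z+1)=\Phi(z)+d$. It maps $\Hh_\eta$ into $\Hh_{\eta'}$ and, for $z\in\Hh_\eta$,
\[
\Im\Phi(z)\leq C_0\Im z\quad\text{and}\quad\big|\log\|D\Phi(z)\|\big|\leq C_0(\Im z)^2.
\]

(d) If $\Omega=\Hh_\eta\cap\Psi(\Hh)$ and $g=\Phi\circ\Psi^{-1}:\Omega\to\Hh_{\eta'}$, then $f\circ X=X\circ g$ in $\Omega$, and $f(X(z))\in L$ for $z\in\Hh_\eta\setminus\Omega$.
\end{lemma}

\begin{proof}
We first write $f=Q\circ\iota$ in $V$, where $Q$ is a polynomial and $\iota$ is univalent. Let $Q_1$ be a polynomial whose zeros are those of $f'$ in $\overline V$, with the same multiplicities. Near $\overline V$ we have $f=Q_0+Q_1^2f_1$, where $Q_0$ is a polynomial and $f_1$ is holomorphic. Applying Runge's theorem to $f_1$, we obtain polynomials $Q$ such that
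\[
Q\to f,\quad Q'/f'\to1\quad\text{and}\quad(f-Q)/(Q')^2\to0,
\]
uniformly near $\overline V$. Write $Q(z+v)=Q(z)+Q'(z)v+v^2Q_2(z,v)$, where $Q_2$ is uniformly bounded for $z$ near $\overline V$ and small $v$. By Rouch\'e's theorem, the equation
\[
t+t^2Q_2(z,Q'(z)t)=\frac{f(z)-Q(z)}{Q'(z)^2}
\]
has a unique small solution $t(z)$, which is holomorphic near $\overline V$ and tends uniformly to $0$ as $Q\to f$. Then $\iota(z)=z+Q'(z)t(z)$ satisfies $f=Q\circ\iota$, and we fix $Q$ so close to $f$ that $\iota$ is univalent in $V$.

The set $L_0=\iota(L)$ is a full continuum, which contains a critical point of $Q$ and lies in a component $L_1$ of $Q^{-1}(L)$. Take a Jordan domain $W_0$, with $L\subset W_0\Subset V$, such that $\overline{W_0}\setminus L$ contains no critical value of $Q$. The component $W_1$ of $Q^{-1}(W_0)$ containing $L_1$ is a Jordan domain, and $Q:W_1\to W_0$ is proper of some degree $d\geq2$. Each component of the preimage in $W_1$ of the annulus $W_0\setminus L$ is an annulus with $\partial W_1$ as one boundary component, so there is only one of them. Hence $L_1$ is full and $Q:W_1\setminus L_1\to W_0\setminus L$ is a covering of degree $d$.

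For $j=0,1$, let $E_j:\Hh\to\C\setminus L_j$ be the map $e^{-2\pi iz}$ followed by a conformal map of the exterior of the unit disc onto $\C\setminus L_j$. Put $X=\iota^{-1}\circ E_0$ on a thin strip $\Hh_{\eta'}$; this gives~(a). Let $\Psi$ be a lift of the inclusion $\C\setminus L_1\to\C\setminus L_0$, so that $E_0\circ\Psi=E_1$. It is the lift of a univalent self-map of the exterior of the unit disc fixing $\infty$, so~(b) holds, the inequality being Schwarz's lemma.

For small $\Im z>0$, define $\Phi$ as a lift satisfying $E_0\circ\Phi=\iota\circ Q\circ E_1$. Then $\Phi(z+1)=\Phi(z)+d$, and $\Im\Phi(z)\to0$ as $\Im z\to0$. By reflection, $\Phi$ extends across $\R$, with $\Phi'>0$ on $\R$. So it is univalent in a thin strip. The function $y|\Phi'(x+iy)|/\Im\Phi(x+iy)$ is real analytic near $\R$, periodic in $x$, even in $y$ and equal to $1$ when $y=0$. This gives~(c) for small $\eta$.

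Finally, if $z\in\Omega$, then $f(X(z))=Q(E_1(\Psi^{-1}(z)))=X(g(z))$. If $z\in\Hh_\eta\setminus\Omega$, then $E_0(z)\in L_1$, so $f(X(z))=Q(E_0(z))\in L$.
\end{proof}

For $z\in\Omega$, put $u(z)=\log\|D\Psi^{-1}(z)\|$. By the Schwarz--Pick lemma, $u\geq0$. By Lemma~\ref{external}, we have $g(z+1)=g(z)+d$,
\begin{equation}\label{gainloss}
\Im g(z)\leq C_0\Im z\quad\text{and}\quad\log\|Dg(z)\|\geq u(z)-C_0(\Im z)^2.
\end{equation}
So each step of an orbit brings a gain $u(z)$ and a possible loss $C_0(\Im z)^2$. The main difficulty is to show that the losses cannot outweigh the gains, however long the orbit.

\begin{lemma}\label{expand}
There exists $\eps\in(0,\eta)$ such that, if $z_j=g^j(z_0)\in\Omega\cap\Hh_\eps$ for $0\leq j<n$, then
\[
\|Dg^n(z_0)\|\geq\frac12\exp\Big(\sum_{j=0}^{n-1}(\Im z_j)^2\Big).
\]
\end{lemma}

We first explain why this result is sufficient.

\begin{proof}[Proof of Theorem~\ref{visits}, assuming Lemma~\ref{expand}]
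Decreasing $\eps$, we can assume that $\eps<1$ and $\Hh_\eps\subset\Phi(\Hh_\eta)$, so that $\gamma=\Psi\circ\Phi^{-1}$ is defined in $\Hh_\eps$. Put $D=D_{\eps/9}$.

By Lemma~\ref{external}(d), a finite orbit of $f$ in $D\setminus L$ lifts to an orbit $z_0,\ldots,z_n$ of $g$ in $\Hh_{\eps/9}$. We claim that, for $0\leq l\leq n$, the map $\gamma^l$ is defined in $B(z_n,1)$ and
\begin{equation}\label{pull}
\gamma^l(B(z_n,1))\subset B(z_{n-l},2)\subset\Hh_\eps.
\end{equation}
This is clear for $l=0$. If it holds for all indices less than $l$, then $\gamma^l$ is defined in $B(z_n,1)$ and, by Lemma~\ref{expand}, $\|D\gamma^l\|\leq2$ wherever $\gamma^l$ takes values in $\Hh_\eps$. So the image of a radius of $B(z_n,1)$ cannot reach the boundary of $B(z_{n-l},2)$. This proves~\eqref{pull}.

Let $z\in\Hh_{\eps/9}$. Take a disc $\Delta$ with centre $X(z)$ such that the concentric disc $2\Delta$ of twice the radius lies in $X(B(z,1/2))$. Let $\mathcal F_n$ be the set of branches $\sigma$ of $f^{-n}$ on $2\Delta$ such that $f^j(\sigma(2\Delta))\subset D_\eps\setminus L$, for $0\leq j\leq n$. By~\eqref{pull} and the invariance of $L$, every point $\zeta$ with $\zeta,\ldots,f^n(\zeta)\in D$ and $f^n(\zeta)\in\Delta$ lies in $\sigma(\Delta)$ for some $\sigma\in\mathcal F_n$. Since $Z$ is covered by finitely many such discs $\Delta$, it is enough to show that
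\begin{equation}\label{branches}
\sum_n\sum_{\sigma\in\mathcal F_n}\area\sigma(\Delta)<\infty.
\end{equation}

Suppose that almost every point of $\Delta$ stays in $D_\eps\setminus L$ for all time. Then, by continuity, every point of $\Delta$ stays in $\overline{D_\eps}$, so the derivatives $(f^n)'$ are bounded at each point of $\Delta$. Take a point of $\Delta$ that stays in $D_\eps\setminus L$ and lift its orbit to an orbit $(z_n)$ in $\Omega\cap\Hh_\eps$. By Lemma~\ref{L}(a), $\Im z_n$ is bounded away from $0$ on a subsequence. On this subsequence, $|(f^n)'(X(z_0))|$ is comparable to $\|Dg^n(z_0)\|$, which tends to infinity by Lemma~\ref{expand}. This is a contradiction.

Hence there exist $n_0\in\N$ and a set $\Delta'\subset\Delta$ of positive area, each point of which leaves $D_\eps\setminus L$ within $n_0$ steps. If $\sigma\in\mathcal F_n$, then the points of $\sigma(\Delta')$ first leave $D_\eps\setminus L$ at a time in $(n,n+n_0]$. Distinct members of $\mathcal F_n$ have disjoint images, so
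\[
\sum_n\sum_{\sigma\in\mathcal F_n}\area\sigma(\Delta')\leq n_0\area D_\eps.
\]
By Koebe's distortion theorem, $\area\sigma(\Delta)/\area\sigma(\Delta')$ is bounded independently of $\sigma$, and~\eqref{branches} follows.
\end{proof}

The rest of this section is devoted to the proof of Lemma~\ref{expand}. We start by showing that, where the gain and the loss are both small, $g$ is well behaved on a large hyperbolic disc.

\begin{lemma}\label{balls}
There exists $C_1\geq1$ such that, with
\[
b(z)=C_1\big(u(z)+(\Im z)^2\big),
\]
the following holds. If $z\in\Omega$, $R>0$ and $b(z)e^{2R}\leq1$, then
\[
B(z,R)\subset\Omega\quad\text{and}\quad g(B(z,R))\subset B\big(g(z),R+b(z)e^{2R}\big).
\]
\end{lemma}

\begin{proof}
Write $y=\Im z$, $u=u(z)$ and $\zeta=\Psi^{-1}(z)$. The Schwarz--Pick lemma for derivatives~\cite{Be} gives, for any holomorphic self-map $\Psi$ of $\Hh$,
\[
\frac{1-\|D\Psi(\zeta')\|}{1+\|D\Psi(\zeta')\|}\leq e^{2\rho(\zeta,\zeta')}\,\frac{1-\|D\Psi(\zeta)\|}{1+\|D\Psi(\zeta)\|},\quad\text{for }\zeta'\in\Hh.
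\]
Since $\|D\Psi(\zeta)\|=e^{-u}$, it follows that $\|D\Psi(\zeta')\|\geq1-ue^{2\rho(\zeta,\zeta')}$.

Take $C_1\geq4$ and put $R'=R+4ue^{2R}\leq R+1$. The image under $\Psi$ of a curve of hyperbolic length $R'$ starting at $\zeta$ has length at least $R'-\frac12ue^{2R'}\geq R$. So $\Psi^{-1}$ can be continued along every geodesic from $z$ of length less than $R$, and takes values in $B(\zeta,R')$. Thus $B(z,R)\subset\Psi(B(\zeta,R'))$.

Since $\Im\zeta\leq y$, both $B(z,R)$ and $B(\zeta,R')$ lie below height $ye^{R+1}\leq eC_1^{-1/2}$, which is less than $\eta$ if $C_1$ is large. In particular, $B(z,R)\subset\Omega$. By Lemma~\ref{external}(c), at distance $s<R'$ from $\zeta$ we have $\|D\Phi\|\leq1+Cy^2e^{2s}$, where $C$ depends only on $C_0$ and $\eta$. Integrating along radii gives
\[
\Phi(B(\zeta,R'))\subset B\big(g(z),R'+4Cy^2e^{2R}\big),
\]
and the result follows if $C_1\geq4C$.
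\end{proof}

As the heights tend to $0$, these large discs become horodiscs. For $x\in\R$ and $r>0$, let $H(x,r)$ be the open disc in $\Hh$ of diameter $r$ which is tangent to $\R$ at $x$. A {\it chain} of length $n$ is a sequence of triples $(x_j,r_j,b_j)$, $0\leq j\leq n$, with $x_j\in\R$, $r_j>0$ and $b_j\geq r_j^2$, such that
\begin{equation}\label{chain}
H(x_j,tr_j)\subset\Omega\quad\text{and}\quad g(H(x_j,tr_j))\subset H\big(x_{j+1},tr_{j+1}e^{b_jt^2}\big),
\end{equation}
whenever $j<n$, $t>0$ and $b_jt^2<1$. Any block of consecutive terms of a chain is a chain. We also obtain a chain if we replace $(x_j,r_j,b_j)$ by $(x_j+d^jk,\lambda r_j,\lambda^2b_j)$, where $k\in\Z$ and $\lambda>0$.

\begin{lemma}\label{limits}
Let $n$ be fixed.

(a) A sequence of chains of length $n$, in which $x_0$ and all the $b_j$ are bounded and $r_0$ is bounded away from $0$, has a subsequence converging to a chain.

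(b) Consider a sequence of orbits $z_0,\ldots,z_n$ of $g$ in $\Omega$ for which $\beta=\sum_{j=0}^nb(z_j)$ tends to $0$, $\Re z_0$ is bounded and $\beta^{-1/2}\Im z_0$ is bounded away from $0$. Then, along a subsequence, the triples
\[
(x_j,r_j,b_j)=\big(\Re z_j,\ \beta^{-1/2}\Im z_j,\ \beta^{-1}b(z_j)\big),\quad 0\leq j\leq n,
\]
converge to a chain.
\end{lemma}

\begin{proof}
In both cases $r_j^2\leq b_j$, so we can assume that all the $r_j$ and $b_j$ converge, and that $x_0$ converges. Suppose inductively that $j<n$, that $x_j$ converges and that $\lim r_j>0$. Let $t^2\lim b_j<1$. In case~(a) we use~\eqref{chain}, and in case~(b) we use Lemma~\ref{balls} with $e^R=t\beta^{-1/2}$. In either case we obtain discs in $\Omega$ which converge to $H(\lim x_j,t\lim r_j)$. Their images lie in discs centred above $x_{j+1}$, whose lowest points tend to $\R$ and whose highest points are at height $tr_{j+1}e^{b_jt^2}$.

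Every compact subset of the limit horodisc eventually lies in the approximating discs, so this horodisc lies in $\Omega$. Since $g$ is an open map, $x_{j+1}$ is bounded and $\lim r_{j+1}>0$. Passing to a subsequence on which $x_{j+1}$ converges, we find that~\eqref{chain} holds in the limit.
\end{proof}

We now reduce Lemma~\ref{expand} to the following statement about chains.

\begin{lemma}\label{key}
For each $\delta>0$ there exists $m\in\N$ such that every chain of length $4m$ satisfies
\[
\sum_{j=0}^{m-1}r_j^2\leq\delta\sum_{j=0}^{4m}b_j.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{expand}, assuming Lemma~\ref{key}]
Let $\delta=1/(10C_1(C_0+2))$, take $m$ from Lemma~\ref{key} and write $y_j=\Im z_j$. If $\eps$ is small enough, then every orbit $z_0,\ldots,z_{4m}$ in $\Omega\cap\Hh_\eps$ satisfies
\begin{equation}\label{block}
\sum_{j=0}^{m-1}y_j^2\leq2\delta\sum_{j=0}^{4m}b(z_j).
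\end{equation}
Otherwise, there is a sequence of counterexamples with $0\leq\Re z_0<1$ and $y_0\to0$. By~\eqref{gainloss}, these satisfy $\sum_{j=0}^{4m}b(z_j)=O(y_0^2)$. So Lemma~\ref{limits}(b) gives a chain with $\sum_{j=0}^{4m} b_j=1$ and $\sum_{j=0}^{m-1}r_j^2\geq2\delta$, contrary to Lemma~\ref{key}.

Given an orbit $z_0,\ldots,z_{n-1}$ in $\Omega\cap\Hh_\eps$, we apply~\eqref{block} starting at $z_0,z_m,z_{2m},\ldots$, for as long as possible. At most $4m$ indices are omitted on the left, and each index occurs at most five times on the right. Hence
\[
\sum_{j=0}^{n-1}y_j^2\leq\frac1{C_0+2}\sum_{j=0}^{n-1}\big(u(z_j)+y_j^2\big)+4m\eps^2.
\]
Together with~\eqref{gainloss}, this gives
\[
\log\|Dg^n(z_0)\|\geq\sum_{j=0}^{n-1}\big(u(z_j)-C_0y_j^2\big)\geq\sum_{j=0}^{n-1}y_j^2-4m(C_0+2)\eps^2,
\]
and the result follows on decreasing $\eps$.
\end{proof}

For the proof of Lemma~\ref{key} we need three further lemmas. The first shows that the horodiscs of a long chain are small, and so have small total area if they are disjoint. We say that sets in $\Hh$ are {\it disjoint modulo} $1$ if their projections to $\Hh/\Z$ are pairwise disjoint.

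\begin{lemma}\label{small}
For each $\alpha>0$ there exists $\ell(\alpha)\in\N$ with the following property. Given a chain of length $n$, put
\[
\beta=\sum_{j=0}^nb_j,\quad t=\frac1{3\sqrt\beta}\quad\text{and}\quad H_j=H(x_j,tr_j).
\]

(a) If $j+l\leq n$, then $g^l$ is defined in $H_j$ and $g^l(H_j)\subset H(x_{j+l},2tr_{j+l})$.

(b) If $j\leq n-\ell(\alpha)$, then $r_j^2\leq\alpha^2\beta$.

(c) If $I\subset\{0,\ldots,n-\ell(\alpha)\}$ and the discs $H_j$, $j\in I$, are disjoint modulo~$1$, then $\sum_{j\in I}r_j^2\leq4\alpha\beta$.
\end{lemma}

\begin{proof}
(a) Put $t_0=t$ and $t_{l+1}=t_l\exp(b_{j+l}t_l^2)$. By induction, $t_l\leq t\exp(4t^2\beta)<2t$. In particular, $b_{j+l}t_l^2<1$, so~\eqref{chain} gives $g^l(H_j)\subset H(x_{j+l},t_lr_{j+l})$.

(b) Suppose that there is no such $\ell(\alpha)$. After discarding initial terms and normalising, we obtain chains whose lengths tend to infinity, with $\beta=1$, $0\leq x_0<1$ and $r_0>\alpha$. Passing to a subsequence, we can assume that each $r_l$ tends to a limit $r_l^*$ and that the discs $H_0$ all contain a fixed disc $\Delta$. By~(a), we have $g^l(\Delta)\subset\Omega$ and $\Im g^l\leq r_l^*$ on $\Delta$, for all $l$. Since $\sum_l(r_l^*)^2\leq1$, the orbits of the points of $X(\Delta)$ stay in $D_\eta\setminus L$ and tend to $L$. This contradicts Lemma~\ref{L}(a).

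(c) The discs have diameters at most $1/3$, so they embed in $\Hh/\Z$, and by~(b) they lie below height $\alpha/3$. Comparing areas gives $\frac\pi4\sum_{j\in I}r_j^2/(9\beta)\leq\alpha/3$.
\end{proof}

The second lemma shows that the points $x_j$ move like an orbit of a monotone circle map of degree $d$. Let $\Lambda$ be the set of $x\in\R$ such that $\Omega$ contains a vertical segment ending at $x$, along which $g$ has a real limit. We denote this limit by $g(x)$. Then $\Lambda+1=\Lambda$ and $g(x+1)=g(x)+d$. Letting $t\to0$ in~\eqref{chain}, we see that in a chain of length $n$ we have $x_j\in\Lambda$ and $x_{j+1}=g(x_j)$, for $j<n$.

\begin{lemma}\label{monotone}
The function $g$ is non-decreasing on $\Lambda$, and there exists $C_2>0$ such that $|g(x)-dx|\leq C_2$, for $x\in\Lambda$.
\end{lemma}

\begin{proof}
Let $x<x'$ lie in $\Lambda$. The simply connected domain $\Psi(\Hh)$ contains an upper half-plane. So short vertical segments at $x$ and $x'$ can be extended to disjoint simple curves in $\Psi(\Hh)$ which end in vertical rays. As the curves lie in $\Hh$, the ray from $x$ is to the left of the ray from $x'$. By Lemma~\ref{external}(b), the images of the curves under $\Psi^{-1}$ are disjoint curves in $\Hh$, asymptotic to vertical rays in the same order. They start at $\Phi^{-1}(g(x))$ and $\Phi^{-1}(g(x'))$, and $\Phi$ is increasing on $\R$, so $g(x)\leq g(x')$. The second statement follows by comparing $x$ with the integer translates of one point of $\Lambda$.
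\end{proof}

The third lemma gives expansion for chains that almost close up.

\begin{lemma}\label{closing}
For each $q\in\N$ there exists $\kappa\in(0,1)$ with the following property. For each $\alpha>0$ there exists $\tau>0$ such that every chain of length $q$ with $\dist(x_q-x_0,\Z)\leq\tau$ satisfies
\[
(1+\kappa)r_0^2\leq r_q^2+\alpha\sum_{j=0}^qb_j.
\]
\end{lemma}

\begin{proof}
If $\Im z$ is small, then $X$ is univalent in $B(z,1)$ and omits $L$. So, by Koebe's theorems,
\[
|X(z')-X(z)|\leq C\rho(z,z')\dist(X(z),L),\quad\text{for }\rho(z,z')\leq1/2,
\]
where $C$ is an absolute constant. By Lemma~\ref{L}(b), there therefore exists $\kappa\in(0,1)$ such that
\begin{equation}\label{displace}
\rho(z,g^q(z)-k)\geq\kappa,\quad\text{for } k\in\Z,
\end{equation}
whenever $\Im z$ is small and $g^q(z)$ is defined.

Suppose that, with this $\kappa$, the conclusion fails for some $\alpha$. We normalise the counterexamples so that $r_0=1$ and $0\leq x_0<1$; then $\sum_j b_j<2/\alpha$. By Lemma~\ref{limits}(a), there is a chain with $r_0=1$, $r_q^2\leq1+\kappa$ and $x_q=x_0+k$, where $k\in\Z$. By~\eqref{chain}, for small $t$ the map $g^q-k$ sends $H(x_0,t)$ into $H(x_0,r_qt(1+O(t^2)))$.

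We conjugate $g^q-k$ by the isometry $\zeta=-1/(z-x_0)$, which maps $H(x_0,t)$ onto $\{\Im\zeta>1/t\}$. The result is a holomorphic map $G$ of a half-plane $\{\Im\zeta>Y\}$ into $\Hh$ such that
\[
\Im G(\zeta)\geq(1-o(1))\,r_q^{-1}\Im\zeta,\quad\text{as }\Im\zeta\to\infty.
\]
By the Julia--Wolff theorem, there exists $\lambda\in[0,\infty)$ such that $\Im G(\zeta)\geq\lambda(\Im\zeta-Y)$ throughout the half-plane and $G(iv)/(iv)\to\lambda$ as $v\to\infty$. Thus $\lambda\geq1/r_q$.

If $\lambda>1$, then $\Im G^n\to\infty$ in some half-plane. Then, by~\eqref{chain}, the $g$-orbits of the points of a small horodisc at $x_0$ stay in $\Omega$ and their heights tend to $0$. This contradicts Lemma~\ref{L}(a). So $\lambda\leq1$ and, by~\eqref{displace},
\[
\kappa\leq\lim_{v\to\infty}\rho(iv,G(iv))=\log(1/\lambda)\leq\log r_q\leq\tfrac12\log(1+\kappa),
\]
which is impossible.
\end{proof}

We can now prove Lemma~\ref{key}. The main idea is that, because $d\geq2$, a single overlap between two horodiscs forces the rest of the chain to follow a periodic orbit of $x\mapsto dx$ modulo $1$. If the period is long, then the horodiscs within each period are disjoint. If it is short, then Lemma~\ref{closing} applies.

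\begin{proof}[Proof of Lemma~\ref{key}]
We first record the effect of an overlap. Consider a chain of length $n$, with discs $H_j$ as in Lemma~\ref{small}, and real numbers $a_j$ such that $a_{j+1}=da_j$ and $|a_j-x_j|\leq C$ throughout the chain. Suppose that $H_i+k$ meets $H_j$, where $i<j$ and $k\in\Z$. Applying $g^l$ to a common point, with $l=n-j$, we deduce from Lemma~\ref{small}(a) that $|x_{j+l}-x_{i+l}-d^lk|\leq1$. Hence
\begin{equation}\label{overlap}
|a_j-a_i-k|\leq(1+2C)\,d^{\,j-n}.
\end{equation}

Next we choose the constants, in the following order:
\begin{itemize}
\item $\alpha=\delta/20$ and $C_3=2+5C_2$;
\item an integer $q_0\geq\max\{2,\ell(\alpha)\}$ such that $d^{q_0}>1+2C_3$;
\item $\kappa\in(0,1)$, and then $\tau>0$, such that the conclusion of Lemma~\ref{closing} holds for all $q<q_0$, with $\alpha\kappa/q_0$ in place of $\alpha$;
\item $\alpha'>0$ such that $(q_0+4C_3q_0/\tau)(\alpha')^2\leq\alpha\kappa$;
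\item an integer $m\geq\max\{\ell(\alpha),\ell(\alpha')\}$.
\end{itemize}

Take a chain of length $4m$, and define $\beta$ and $H_j$ as in Lemma~\ref{small}. If $H_0,\ldots,H_{m-1}$ are disjoint modulo $1$, then the result follows from Lemma~\ref{small}(c). Otherwise, let $i$ be the least index such that $H_i+k$ meets $H_j$, for some $k\in\Z$ and some $j$ with $i<j<m$. By Lemma~\ref{small}(c), $\sum_{l<i}r_l^2\leq4\alpha\beta$. So it is sufficient to show that
\begin{equation}\label{goal}
\sum_{l=i}^{m-1}r_l^2\leq16\alpha\beta.
\end{equation}

Put $a_l=d^{\,l-4m}x_{4m}$. By Lemma~\ref{monotone}, $|a_l-x_l|\leq C_2$, for $0\leq l\leq4m$. Also put
\[
\omega_l=\frac{d^{\,l-i}k}{d^{\,j-i}-1},\quad\text{for } i\leq l\leq4m.
\]
By~\eqref{overlap},
\[
|a_i-\omega_i|=\frac{|a_j-a_i-k|}{d^{\,j-i}-1}\leq2(1+2C_2)\,d^{\,i-4m},
\]
and therefore
\begin{equation}\label{shadow}
|\omega_l-x_l|\leq C_3,\quad\text{for } i\leq l\leq4m.
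\end{equation}
Modulo $1$, the sequence $(\omega_l)$ is a periodic orbit of $x\mapsto dx$, with least period $q<m$, say. Its terms are multiples of $1/(d^q-1)$, so any two of $q$ consecutive terms are more than $d^{-q}$ apart modulo $1$.

{\it Case 1: $q\geq q_0$.} Let $i\leq l<m$, and consider the chain formed by the terms with indices $l,\ldots,l+3q$, together with the discs that Lemma~\ref{small} associates to this shorter chain. The first $q$ of these discs are disjoint modulo $1$. Indeed, by~\eqref{overlap} and~\eqref{shadow}, an overlap would put two of $\omega_l,\ldots,\omega_{l+q-1}$ within distance $(1+2C_3)d^{-2q}<d^{-q}$ of each other modulo $1$. So, by Lemma~\ref{small}(c),
\[
\sum_{s=l}^{l+q-1}r_s^2\leq4\alpha\sum_{s=l}^{l+3q}b_s.
\]
We sum this over the indices $l=i,i+q,i+2q,\ldots$ that are less than $m$. Each $b_s$ occurs at most four times, so~\eqref{goal} holds.

{\it Case 2: $q<q_0$.} For fixed $l\geq i$, the points
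\[
x_{l+sq}-(\omega_{l+sq}-\omega_l),\quad s\geq0,\ l+sq\leq 4m,
\]
form an orbit of the map $x\mapsto g^q(x)-(\omega_{l+q}-\omega_l)$, since the numbers in brackets are integers and $g^q(x+1)=g^q(x)+d^q$. This map is non-decreasing on its domain, by Lemma~\ref{monotone}, so the orbit is monotone. Thus $\xi_l=x_l-\omega_l$ is monotone along each residue class modulo $q$. By~\eqref{shadow}, there are at most $2C_3q/\tau$ indices $l\in[i,m)$ for which $|\xi_{l+q}-\xi_l|>\tau$. For all the other $l\in[i,m)$ we have $\dist(x_{l+q}-x_l,\Z)\leq\tau$, so Lemma~\ref{closing} gives
\[
(1+\kappa)r_l^2\leq r_{l+q}^2+\frac{\alpha\kappa}{q_0}\sum_{s=l}^{l+q}b_s.
\]
By Lemma~\ref{small}(b), $r_l^2\leq(\alpha')^2\beta$ for all $l\leq3m$. We use this for the exceptional indices and for $m\leq l<m+q$. Summing over $l\in[i,m)$, we obtain
\[
(1+\kappa)\sum_{l=i}^{m-1}r_l^2\leq\sum_{l=i}^{m-1}r_l^2+q(\alpha')^2\beta+\alpha\kappa\beta+\frac{4C_3q}{\tau}(\alpha')^2\beta.
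\]
By the choice of $\alpha'$, it follows that $\sum_{l=i}^{m-1}r_l^2\leq2\alpha\beta$. So~\eqref{goal} holds in this case too.
\end{proof}

This completes the proof of Lemma~\ref{expand}, and hence of Theorems~\ref{visits} and~\ref{main}.

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{fatou}]
Since $U$ is bounded and periodic, it is a simply connected attracting basin, parabolic basin or Siegel disc, and $f^p:U\to U$ is proper. In the first two cases $U$ contains a critical point of $f^p$, for otherwise $f^p$ would be a conformal automorphism of $U$. This is impossible in the attracting case by Schwarz's lemma. In the parabolic case, it would allow us to extend the inverse of the attracting Fatou coordinate to a non-constant bounded entire function.

So, in all cases, Theorem~\ref{main} applies to $f^p$ and the filling $K$ of $\overline U$. Given an entire function $h$, we obtain a polynomial $P$ and a quasiconformal map $\phi$, conformal in $U$, which conjugates $f^p$ to $\tilde f=P+h$ in a bounded neighbourhood $W$ of $K$. Note that $\tilde f$ is non-constant and has a critical point, so it is not affine.

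The bounded invariant domain $\phi(U)$ lies in a Fatou component of $\tilde f$. If it is not the whole component, then $\phi(z)\in F(\tilde f)$ for some $z\in\partial U$. The orbit of $\phi(z)$ lies in $\phi(K)$ so, by equicontinuity, the orbits of all nearby points stay in $\phi(W)$. Then the iterates of $f^p$ are uniformly bounded near $z$, which is impossible since $z\in J(f)$. So $\phi(U)$ is a Fatou component of $\tilde f$.

The first statement follows by taking $h=0$. For the second, take $h(z)=\sum_{n\geq0}2^{-n^2}z^n$. The maximum modulus of $\tilde f$ then satisfies $\log M(r)=O((\log r)^2)$, so $\eps_n=O(\log\log R_n/\log R_n)$. Since $\log R_{n+1}\geq2\log R_n$ for large $n$, condition~\eqref{RS} holds, and $A_R(\tilde f)$ is a spider's web by~\cite[Theorem~1.1]{RS13}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{jordan}]
Roesch and Yin~\cite{RY} proved that every bounded attracting or parabolic Fatou component of a polynomial is a Jordan domain. So the first statement follows from Corollary~\ref{fatou}.

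Graczyk and \'Swi\c{a}tek~\cite{GS} proved that an invariant Siegel disc of bounded type which is compactly contained in the domain of the map has a critical point on its boundary. So Corollary~\ref{fatou} applies to bounded Siegel discs of bounded type, and the rotation number is preserved since $\phi$ is conformal in the disc. The second statement now follows from Zhang's theorem~\cite{Zh} that all Siegel discs of bounded type of rational maps are quasidiscs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{local}]
(a) A polynomial of degree at least $2$ has only finitely many non-repelling cycles, and the property of being repelling is preserved by local topological conjugacies; see~\cite[Sections~8 and~13]{Mi}.

(b) Let $K$ be the interval and let $h=0$. In Section~3 we can take $U$, and hence $L$, to be symmetric in the real axis. The conclusion of Theorem~\ref{visits} persists when $D$ is made smaller, so in Section~2 we can take $D$, $Z$, the curves $\Gamma_j$ and the grid to be symmetric. If $\nu\in\mathcal V$ is fixed by the involution $\nu(z)\mapsto\overline{\nu(\bar z)}$, then $\phi_\nu$ commutes with complex conjugation and the convex set $\mathcal E(\nu)$ is invariant under the involution. So $\mathcal E(\nu)$ contains a symmetric element, and we can apply Kakutani's theorem to the set of symmetric elements of $\mathcal V$. The resulting polynomial is real, and the conjugacy is a quasiconformal map preserving $\R$, so its restriction to $\R$ is quasisymmetric.
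\end{proof}

\end{document}
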